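\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,bbm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\dd}{\mathbbm{d}}
\newcommand{\mm}{\mathbbm{m}}
\newcommand{\I}[1]{\mathbbm{1}_{\{#1\}}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\fix}{\mathfrak{F}}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\convdist}{\stackrel{d}{\longrightarrow}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The Brownian CRT and the triangle condition]{The Brownian continuum random tree as the scaling limit of critical percolation under the triangle condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on any unimodular transitive graph satisfying the triangle condition, a critical percolation cluster conditioned to be large converges to Aldous' Brownian continuum random tree in the Gromov--Hausdorff--Prokhorov sense. We also show that the incipient infinite cluster exists, and we find first-order asymptotics for the susceptibility, the volume tail and the intrinsic one-arm probability. No lace expansion is used: the limit is identified through its fixed point equation.
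\end{abstract}
\maketitle

\section*{Introduction}
\noindent Aldous' Brownian continuum random tree (BCRT) \cite{A1,A3} describes the large-scale geometry of many random discrete structures. Examples include critical Galton--Watson trees of finite variance \cite{A3}, unordered trees \cite{HM}, random graphs from subcritical classes \cite{PSW} and uniform spanning trees of high-dimensional tori \cite{ANS}. In each case, the proof has access to a branching property or to an exact sampling algorithm.

Albenque and Goldschmidt \cite{AG} suggested a route which needs neither. They showed that, up to scale, the BCRT is the only law on continuum trees which is preserved by a certain operation that glues three copies together. Their motivation was the possibility of proving limit theorems for models which satisfy such a recursion only approximately.

Critical percolation is a natural test for this idea. Its clusters contain cycles, their parts are dependent, and the critical point is generally unknown. Aizenman and Newman \cite{AN} introduced the \emph{triangle condition} as a criterion for these clusters to behave like critical branching processes. It is known to hold on $\mathbb{Z}^d$ for $d\ge 11$ \cite{HS90,FH}, on non-amenable hyperbolic transitive graphs \cite{Hhyp}, on the product of a regular tree of degree at least 3 with $\mathbb{Z}^d$ \cite{Hnon}, and on sufficiently non-amenable transitive graphs \cite{Sch}. It implies that the basic critical exponents take their mean-field values \cite{AN,BA,KN,Hder}.

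These consequences are all bounds \emph{up to constant factors}. To our knowledge, the limit theorems obtained so far (for the incipient infinite cluster, for the volume tail or for the whole cluster) require further information about the graph, typically a convergent lace expansion or pointwise estimates for the two-point function of $\mathbb{Z}^d$. We review them in Section 4.

In this paper, we prove that the triangle condition is enough by itself, on every unimodular transitive graph. In particular, large critical clusters on any Cayley graph of a non-elementary hyperbolic group converge to the BCRT.

There are two main steps. The first is to show that what a large cluster looks like near its root is asymptotically independent of its global shape. We deduce this from a uniqueness theorem for certain $\sigma$-finite measures, which we prove by Hopf's argument from ergodic theory. The second step is to split the cluster at the branch-point of three uniform vertices. By the first step, the interaction between the three pieces contributes only a constant factor. Every subsequential limit therefore solves a version of the equation of \cite{AG}, and this forces it to be the BCRT.

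Section 1 collects the definitions and states our results. Section 2 deals with the incipient infinite cluster and Section 3 with the scaling limit. We discuss related work and some remaining questions in Section 4.

\section{Overview of definitions and results}

\subsection{The BCRT and its fixed point equation}
\noindent The BCRT $(\TT,\dd,\mm)$ is the measured $\mathbb{R}$-tree encoded by twice a standard Brownian excursion. We call a point sampled from $\mm$ \emph{uniform}. The distance between two independent uniform points has density $xe^{-x^2/2}$. The greatest distance from a uniform point has the law of twice the maximum of the excursion, and so has mean $\sqrt{2\pi}$. We will use two further results.

\begin{thm}[Aldous \cite{A94}; see also \cite{AG}]\label{th:aldous}
Take three independent BCRT's, the $i$th carrying two independent uniform points $g_i$ and $x_i$. Let $(\Delta_1,\Delta_2,\Delta_3)$ be an independent $\mathrm{Dirichlet}(1/2,1/2,1/2)$ vector. Multiply the distances in the $i$th tree by $\Delta_i^{1/2}$ and its measure by $\Delta_i$, and identify $g_1,g_2,g_3$. The result is a BCRT, in which $x_1,x_2,x_3$ are independent uniform points.
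\end{thm}

\begin{thm}[\cite{GPW,Lohr,ALW}; see also \cite{ANS}]\label{th:ghp}
Let $X_n$ be random finite metric spaces, equipped with their uniform probability measures. Suppose that, for every $N$, the matrix of distances between $N$ independent uniform points of $X_n$ converges in distribution to that of the BCRT. Suppose also that, for every $\delta>0$, the reciprocal of the smallest measure of a ball of radius $\delta$ in $X_n$ is tight. Then $X_n\convdist(\TT,\dd,\mm)$ in the Gromov--Hausdorff--Prokhorov (GHP) topology.
\end{thm}

\subsection{Percolation and the triangle condition}
\noindent Throughout, $G=(V,E)$ is an infinite, connected, locally finite, vertex-transitive graph. We write $d_G$ for its distance and $B_R$ for the ball of radius $R$ about a fixed vertex $o$. We assume that $G$ is \emph{unimodular}, which means that the \emph{mass-transport principle}
\[
\sum_{x}F(o,x)=\sum_x F(x,o)
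\]
holds for all $F:V^2\to[0,\infty]$ which are invariant under the diagonal action of $\Aut(G)$. Every Cayley graph is unimodular \cite{LP}.

Under $\PP_p$, each edge is open independently with probability $p$, and $\omega\in\{0,1\}^E$ denotes the configuration. A \emph{cluster} is a component of the open subgraph. We write $K$ for the cluster of $o$, $|K|$ for its number of vertices and $d$ for the graph distance within a cluster. Let $p_c$ be the critical probability and let
\[
\chi=\chi(p)=\EE_p|K|,\qquad T(x,y)=\PP_{p_c}(x\lr y).
\]
Powers of $T$ are matrix powers. Our standing assumption is the triangle condition:
\begin{equation}\label{eq:tri}
T^3(o,o)=\sum_{x,y}T(o,x)T(x,y)T(y,o)<\infty .
\end{equation}
It implies that $p_c<1$. By Harris' inequality, $T(x,z)\le p_c^{-d_G(x,y)}T(y,z)$, so $T^3(x,y)<\infty$ for all $x,y$.

For $p<p_c$, the volume $|K|$ has an exponential tail \cite{AV}, so that $\chi$ is finite and differentiable and Russo's formula applies to it. The consequences of \eqref{eq:tri} which we take from the literature \cite{AN,BA,Sch,Hder} are
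\begin{equation}\label{eq:known}
\frac{c}{p_c-p}\le\chi(p)\le\frac{C}{p_c-p}\quad(p<p_c),\qquad \PP_{p_c}(|K|\ge n)\le \frac{C}{\sqrt n}.
\end{equation}
In particular, $\theta(W,R):=\PP_{p_c}(W\lr B_R^c)\to0$ as $R\to\infty$, for every finite $W\subset V$. We use the BK inequality \cite{Gr} freely.

The cluster of a vertex \emph{off} a set $W$ is its cluster after the deletion of $W$ and of all edges touching $W$. (It is empty if the vertex lies in $W$.) A \emph{bridge} is an open edge whose removal disconnects its cluster. The \emph{backbone} $\beta(x,y)$ is the set of vertices from which there are edge-disjoint open paths to $x$ and to $y$. By Menger's theorem, it is the union of the 2-edge-connected components met by any simple open path from $x$ to $y$. Hence $\beta(y,y')\subset\beta(x,y)\cup\beta(x,y')$ for $x,y,y'$ in the same cluster.

\subsection{The incipient infinite cluster}
\noindent Let $\Omega_1$ be the set of configurations which have an infinite cluster, and in which every finite set of vertices is contained in a finite set left by exactly one open edge. This set is invariant under changing finitely many edges. For $\omega\in\Omega_1$, the infinite cluster is unique, and we call it $C(\omega)$. The bridges which separate a vertex $v\in C(\omega)$ from infinity form an infinite sequence, which we call the \emph{pivotal edges} of $v$. Different vertices give sequences with the same tail. The backbone $\beta(v,\infty)$ is the union of the 2-edge-connected components along this sequence.

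\begin{defn}\label{def:inc}
An \emph{incipient measure} is a measure $\Lambda$ on $\Omega_1$ such that
\begin{enumerate}
\item[(i)] $\Lambda$ is invariant under $\Aut(G)$;
\item[(ii)] if $F\subset E$ is finite, $\xi\in\{0,1\}^F$ and the event $A$ does not depend on the edges in $F$, then $\Lambda(A\cap\{\omega|_F=\xi\})=\PP_{p_c}(\omega|_F=\xi)\Lambda(A)$;
\item[(iii)] $0<\Lambda(o\lr\infty)<\infty$.
\end{enumerate}
\end{defn}

Such a measure is $\sigma$-finite. For $p<p_c$, define the size-biased law
\[
\nu_p(A)=\chi^{-1}\,\EE_p\big[|K|\mathbbm{1}_A\big].
\]
Our first theorem is proved in Section 2.

\begin{thm}\label{th:iic}
There is exactly one incipient measure $\Lambda$ with $\Lambda(o\lr\infty)=1$. As $p\uparrow p_c$, the law $\nu_p$ converges weakly to the restriction $\nu$ of $\Lambda$ to $\{o\lr\infty\}$.
\end{thm}

The cluster of $o$ under $\nu$ is the \emph{incipient infinite cluster}. Condition (i) cannot be dropped: on a regular tree, one can direct the backbone towards any fixed end without violating (ii) or (iii).

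\subsection{The scaling limit}
\noindent Our main result is proved in Section 3.

\begin{thm}\label{th:main}
Let $G$ be a unimodular transitive graph which satisfies the triangle condition. There exist constants $a,\alpha,\kappa\in(0,\infty)$ such that
\[
\chi(p)\sim\frac{a}{p_c-p}\quad\text{as }p\uparrow p_c,\qquad
\PP_{p_c}(|K|\ge n)\sim\sqrt{\frac{2}{\pi\alpha n}}\quad\text{as }n\to\infty,
\]
and such that the following holds. Let $\sigma=\kappa/\sqrt\alpha$, and let $\widehat K$ be the cluster $K$ equipped with the metric $d/(\sigma\sqrt{|K|})$ and the uniform probability measure. Then, under $\PP_{p_c}(\,\cdot\mid |K|\ge n)$,
\[
\big(\omega,\ |K|/n,\ \widehat K\big)\convdist\big(\omega_\infty,\ U^{-2},\ (\TT,\dd,\mm)\big)
\]
as $n\to\infty$, with the GHP topology in the last coordinate. Here $\omega_\infty$ has law $\nu$, $U$ is uniform on $[0,1]$, and the three limits are independent.
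\end{thm}

The constants are given by $\EE_p|K|^2\sim\alpha\chi^3$ and $\EE_p\sum_{x\in K}d(o,x)\sim\kappa\chi^2$.

\begin{cor}\label{cor:arm}
As $r\to\infty$, we have $\PP_{p_c}\big(\max_{x\in K}d(o,x)\ge r\big)\sim 2\kappa/(\alpha r)$.
\end{cor}

\section{Uniqueness of the incipient infinite cluster: proof of Theorem~\ref{th:iic}}

\noindent In the first two subsections, $\Lambda$ and $\Lambda'$ are arbitrary incipient measures and $p=p_c$. We will join their infinite clusters by an edge and show that the result is stationary along its backbone. Ergodic averages taken in the two directions must then agree, although they are determined by independent configurations.

\subsection{A two-ended cluster}
\noindent The infinite clusters of two independent configurations may intersect infinitely often. However, the backbone of one eventually avoids the whole of the other.

\begin{prop}\label{prop:avoid}
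For $\Lambda\otimes\Lambda'$-almost every $(\omega,\omega')$, the following holds for all $v\in C(\omega')$ and $r\ge0$. Only finitely many vertices of the backbone $\beta(v,\infty)$ of $\omega'$ lie within $d_G$-distance $r$ of $C(\omega)$.
\end{prop}

\begin{proof}
Let $W$ be a finite set containing $z$, and let $A$ be an increasing event depending on the edges inside $W$. The event $\{W\lr\infty\}$ has finite measure and does not depend on those edges. We may therefore condition on the other edges and apply the BK inequality, using (ii). This shows that the event that $A$ and $\{z\lr\infty\}$ occur disjointly has $\Lambda$-measure at most $\PP_{p_c}(A)\Lambda(o\lr\infty)$. Letting $W\uparrow V$, we obtain
\[
\Lambda'(z\in\beta(v,\infty))\le c\,T(v,z),\qquad \Lambda(u,z\in C(\omega))\le c\,T^2(u,z)
\]
for a constant $c$. For the second bound, note that if $u,z\in C(\omega)$ then some vertex has edge-disjoint open paths to $u$, to $z$ and to infinity. So the integral over $\{u\in C(\omega)\}$ of the number of vertices in the statement is at most
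\[
c^2\sum_{z,z':\,d_G(z,z')\le r}T^2(u,z)T(z',v)\le c^2|B_r|\,p^{-r}\,T^3(u,v)<\infty .
\]
There are countably many choices of $u$, $v$ and $r$, and the result follows.
\end{proof}

For an oriented edge $e=(e^-,e^+)$, let $\mathcal G_e$ be the set of pairs $(\omega,\omega')$ such that $e^-\in C(\omega)$ and the cluster $C'$ of $e^+$ in $\omega'$ off $C(\omega)$ is infinite. On $\mathcal G_e$, set
\[
\mathcal D=C(\omega)\cup\{e\}\cup C'.
\]
This graph has two ends. We call the end in $C(\omega)$ the \emph{past} and the end in $C'$ the \emph{future}. The bridges which separate the ends, oriented towards the future, form a sequence $(e_i)_{i\in\mathbb Z}$ with $e_0=e$.

Let $\mu_e$ be the image of $(\Lambda\otimes\Lambda')|_{\mathcal G_e}$ under the map to $\mathcal D$, with its ends so labelled. Let $\mu_{\Lambda,\Lambda'}=\sum_{e:\,e^-=o}\mu_e$, viewed as a measure on pairs $(\mathcal D,e_0)$. It is finite, by (iii).

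\begin{prop}\label{prop:stat}
If $f\ge0$ is measurable and $\Aut(G)$-invariant, then $f(\mathcal D,e_1)$ and $f(\mathcal D,e_0)$ have the same integral under $\mu_{\Lambda,\Lambda'}$.
\end{prop}

\begin{proof}
Fix $e=(u,v)$ and $e'=(u',v')$. We claim that
\begin{equation}\label{eq:shift}
\mu_e\text{ restricted to }\{e_1=e'\}\quad\text{equals}\quad\mu_{e'}\text{ restricted to }\{e_{-1}=e\}.
\end{equation}
On either side, $\mathcal D=C\cup\{e\}\cup S\cup\{e'\}\cup C''$. Here $C\ni u$ and $C''\ni v'$ are infinite, and $S$ is a finite connected subgraph in which no bridge separates $v$ from $u'$. Fix $S$. Let $s$ be its number of edges, let $\partial S$ be the set of other edges of $G$ which touch it, and let $n=n(C)$ be the number of edges of $\partial S$ which do not touch $C$.

For $W\subset V$, write $\Lambda'_{v',W}$ for the image of $\Lambda'$ under the map to the cluster of $v'$ off $W$, restricted to infinite clusters. We will show that both sides of \eqref{eq:shift} give $(C,C'')$ the measure
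\begin{equation}\label{eq:both}
\I{u\in C,\ C\cap S=\emptyset}\;p^{s+1}(1-p)^{n-1}\;\Lambda(C(\omega)\in dC)\;\Lambda'_{v',C\cup S}(dC'').
\end{equation}

Under $\mu_e$, we have $C=C(\omega)$. Given $C$, we require that $e'$ and the edges of $S$ are open in $\omega'$, and that the other $n-1$ edges of $\partial S$ not touching $C$ are closed. The cluster $C''$ does not depend on these edges. So \eqref{eq:both} follows from (ii) for $\Lambda'$.

Under $\mu_{e'}$, we have $C(\omega)=C\cup\{e\}\cup S$. Let $\omega_0$ be obtained from $\omega$ by closing every edge which touches $S$. We require that $C(\omega_0)=C\ni u$, that $e$ and the edges of $S$ are open, and that the rest of $\partial S$ is closed. By (ii) for $\Lambda$, this has measure
\[
p^{s+1}(1-p)^{|\partial S|-1}\Lambda(C(\omega_0)\in dC).
\]
On the other hand, $C(\omega)$ misses $S$ precisely when the edges between $S$ and $C(\omega_0)$ are closed, and then $C(\omega)=C(\omega_0)$. Thus, for $C$ disjoint from $S$,
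\[
\Lambda(C(\omega)\in dC)=(1-p)^{|\partial S|-n}\Lambda(C(\omega_0)\in dC).
\]
Since $C''$ is the cluster of $v'$ in $\omega'$ off $C\cup S$, we again obtain \eqref{eq:both}. Summing over $S$ proves \eqref{eq:shift}.

Now apply the mass-transport principle to
\[
F(x,y)=\sum_{e^-=x}\ \sum_{(e')^-=y}\int f(\mathcal D,e')\I{e_1=e'}\,d\mu_e .
\]
The sum $\sum_yF(o,y)$ is the integral of $f(\mathcal D,e_1)$. By \eqref{eq:shift}, $\sum_xF(x,o)$ is the integral of $f(\mathcal D,e_0)$.
\end{proof}

\subsection{Hopf's argument}

\begin{prop}\label{prop:hopf}
The measure $\mu_{\Lambda,\Lambda'}$ is non-zero, and the probability measure $\bar\mu_{\Lambda,\Lambda'}$ obtained by normalising it does not depend on $\Lambda$.
\end{prop}

\begin{proof}
Let $f(H,e)$ be a bounded $\Aut(G)$-invariant function of a connected subgraph $H\subset G$ and an oriented edge $e$ of $H$. Suppose that, for some $r$, it depends only on $e$ and on the ball of radius $r$ about $e$ in $H$. Such functions determine any finite measure on pairs $(\mathcal D,e)$ with $e^-=o$ which is invariant under the stabiliser of $o$, and $\mu_{\Lambda,\Lambda'}$ is such a measure.

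For $\omega\in\Omega_1$, list the pivotal edges of a vertex of $C(\omega)$, oriented towards infinity. Let $f^{\mathrm{out}}(\omega)$ be the upper limit of the Ces\`aro averages of $f(C(\omega),\cdot)$ along this list. Define $f^{\mathrm{in}}(\omega)$ in the same way, but with each edge reversed. Neither quantity depends on the choice of vertex, or on any finite set of edges.

By Proposition~\ref{prop:stat}, the sequence $(f(\mathcal D,e_i))_{i\in\mathbb Z}$ is stationary under $\mu_{\Lambda,\Lambda'}$. By Birkhoff's theorem, its forward and backward averages converge almost everywhere to the same limit. The backward limit is $f^{\mathrm{in}}(\omega)$, since the past side of $\mathcal D$ is $C(\omega)$.

The forward limit is $f^{\mathrm{out}}(\omega')$. Indeed, by Proposition~\ref{prop:avoid}, beyond some pivotal edge the backbone of $e^+$ in $\omega'$ stays at distance more than $r+1$ from $C(\omega)$. This part of the backbone lies intact in $C'$. So, from some point on, $C'$ and $C(\omega')$ have the same pivotal edges and the same balls of radius $r$ about them. Using (i), we conclude that, for every oriented edge $e$,
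\begin{equation}\label{eq:inout}
f^{\mathrm{in}}(\omega)=f^{\mathrm{out}}(\omega')\quad\text{almost everywhere on }\mathcal G_e .
\end{equation}

Next, by Proposition~\ref{prop:avoid}, for almost every pair $(\omega,\omega')$ there is an infinite open path in $\omega'$ which is disjoint from $C(\omega)$. Take a shortest path in $G$ from it to $C(\omega)$, and open all but the last edge of this path in $\omega'$. The resulting pair lies in some $\mathcal G_e$. There are countably many ways of opening finitely many edges and, by (ii), the preimage of a null set under each of them is null.

It follows that some $\mathcal G_e$ has positive measure, and so $\mu_{\Lambda,\Lambda'}\neq0$. Since $f^{\mathrm{out}}$ ignores finite changes, it also follows that the equality in \eqref{eq:inout} holds $\Lambda\otimes\Lambda'$-almost everywhere. By Fubini's theorem, $f^{\mathrm{out}}$ is then $\Lambda'$-almost everywhere constant. By Birkhoff's theorem, this constant is $\int f(\mathcal D,e_0)\,d\bar\mu_{\Lambda,\Lambda'}$. This integral therefore depends only on $\Lambda'$.
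\end{proof}

\begin{prop}\label{prop:unique}
Any two incipient measures are proportional.
\end{prop}

\begin{proof}
We first show that two incipient measures $\Lambda,\Lambda'$ cannot be mutually singular. The law of the past side of $\mathcal D$ under $\bar\mu_{\Lambda,\Lambda'}$ is absolutely continuous with respect to the image of $\Lambda$ under $\omega\mapsto C(\omega)$. By Proposition~\ref{prop:hopf}, $\bar\mu_{\Lambda,\Lambda'}=\bar\mu_{\Lambda',\Lambda'}$, so the same holds with $\Lambda'$ in place of $\Lambda$. The two images are therefore not mutually singular.

Changing finitely many edges which do not touch $C(\omega)$ leaves $C(\omega)$ unchanged. So (ii) implies that, under either measure and conditionally on $C(\omega)$, the edges not touching $C(\omega)$ are independent and open with probability $p_c$. Hence $\Lambda$ and $\Lambda'$ are themselves not mutually singular.

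Now suppose that $\Lambda\ne\Lambda'$ and that both give measure 1 to $\{o\lr\infty\}$. By (i) and (ii), the density $\rho=d\Lambda/d(\Lambda+\Lambda')$ is almost everywhere invariant under each automorphism, and under changing any one edge. Thus the measures $(2\rho-1)_\pm\cdot(\Lambda+\Lambda')$ satisfy (i) and (ii). They give the same finite measure to $\{o\lr\infty\}$. This is non-zero, since otherwise both would vanish, by (i). So they are mutually singular incipient measures, which is impossible.
\end{proof}

\subsection{Existence, and independence of scales}
\noindent From now on, $p<p_c$ unless otherwise stated. We need a simple way of finding bridges.

\begin{prop}\label{prop:flow}
Let $W\subset B_R$ and $x_1,\dots,x_j\notin B_R$. Suppose that there are edge-disjoint open paths from $W$ to $x_1,\dots,x_j$. Then either there are $j+1$ edge-disjoint open paths from $W$ to $x_1,\dots,x_j$ and $B_R^c$ respectively, or some set $W'$ with $W\subset W'\subset B_R$ is left by exactly $j$ open edges.
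\end{prop}

\begin{proof}
View the paths as a flow, with unit capacities on the open edges. Let $W'$ be the set of vertices which can be reached from $W$ along unused open edges, or backwards along used ones. If $W'\not\subset B_R$, we can augment the flow and obtain the first alternative. Otherwise, every open edge leaving $W'$ carries one unit of flow outwards, so there are exactly $j$ of them.
\end{proof}

Let $\Cut(W,R)$ be the event that some $W'$ with $W\subset W'\subset B_R$ is left by exactly one open edge. It depends on finitely many edges. The case $j=1$ and the BK inequality give
\begin{equation}\label{eq:cut}
\chi^{-1}\sum_x\PP_p\big(W\lr x,\ \Cut(W,R)\text{ fails}\big)\le|W|\,\theta(W,R)+|B_R|/\chi .
\end{equation}

We record the global shape of a finite connected graph $H$ with root $b$ by its \emph{profile}
\[
\Xi(H,b)=\big(m,(D_{kl})_{k,l\ge0}\big),\qquad m=|H|/\chi^2,\quad D_{kl}=d_H(y_k,y_l)/\chi .
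\]
Here $y_0=b$, and $y_1,y_2,\dots$ are independent uniform vertices of $H$. Expectations will include these extra random choices. Write $\Xi=\Xi(K,o)$.

If $x,z\in K$, then some vertex has edge-disjoint open paths to $o$, $x$ and $z$. Moreover, $d(o,x)\le|\beta(o,x)|$. So the BK inequality and \eqref{eq:known} give
\[
\nu_p[m]\le1,\qquad\nu_p[D_{01}]\le1,\qquad\nu_p(m\le\epsilon)\le\chi^{-1}\EE_{p_c}\big[|K|\wedge\epsilon\chi^2\big]\le C\sqrt\epsilon .
\]
Hence, under $\nu_p$, the profile is tight in $(0,\infty)\times[0,\infty)^{\mathbb N\times\mathbb N}$. We call a sequence $p\uparrow p_c$ \emph{good} if $\Xi$ converges in distribution along it. The next result completes the proof of Theorem~\ref{th:iic}.

\begin{prop}\label{prop:indep}
An incipient measure exists, and $\nu_p\to\nu$. Along any good sequence, $(\omega,\Xi)$ converges in distribution under $\nu_p$, and the two limits are independent.
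\end{prop}

\begin{proof}
Let $0\le\phi\le1$ be a Lipschitz function of finitely many coordinates of a profile. For finite non-empty $W$, contract $W$ to a single vertex and let $K_W$ be the cluster of that vertex. Define
\[
\Lambda_{p,W}(A)=\chi^{-1}\EE_p\big[|K_W|\,\phi(\Xi(K_W,W))\mathbbm{1}_A\big].
\]
This measure has total mass at most $|W|$. So any sequence $p\uparrow p_c$ has a subsequence along which $\Lambda_{p,W}$ converges weakly to some $\Lambda_W$, for every $W$. By \eqref{eq:cut}, applied to all finite supersets of $W$, the limit $\Lambda_W$ is carried by configurations in which every finite set is contained in one left by exactly one open edge. It is also carried by $\{W\lr\infty\}$, since $\Lambda_{p,W}(W\not\lr B_R^c)\le|B_R|/\chi$.

Let $W\subset W_1\subset B_R$. On $\Cut(W_1,R)\cap\{W\lr B_R^c\}$, the graphs $K_W$ and $K_{W_1}$ consist of the same subgraph, attached by the same bridge to two graphs with at most $|B_R|$ vertices each. Thus their sizes differ by at most $|B_R|$. Their sample points can be coupled to agree unless they fall on the near side of the bridge, and distances between the coupled points then differ by at most $|B_R|$. Using \eqref{eq:cut} off this event, we obtain, for every function $|g|\le1$ of finitely many edges,
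\[
\limsup_{p\uparrow p_c}\Big|\Lambda_{p,W}[g]-\Lambda_{p,W_1}\big[g\I{W\lr B_R^c}\big]\Big|\le2|W_1|\,\theta(W_1,R).
\]
Letting $R\to\infty$ shows that $\Lambda_W$ is the restriction of $\Lambda_{W_1}$ to $\{W\lr\infty\}$. So the measures $\Lambda_W$ increase to a measure $\Lambda^\phi$ on $\Omega_1$.

This measure satisfies (i), because the construction is equivariant. It satisfies (ii), because $K_W$ does not depend on the edges inside $W$. Finally, $\Lambda^\phi(o\lr\infty)=\lim\nu_p[\phi(\Xi)]$. Taking $\phi=1$ gives an incipient measure $\Lambda$ with $\Lambda(o\lr\infty)=1$. For general $\phi$, Proposition~\ref{prop:unique} gives $\Lambda^\phi=\Lambda^\phi(o\lr\infty)\,\Lambda$. As the initial sequence was arbitrary, we conclude that
\[
\nu_p[g(\omega)\phi(\Xi)]-\nu[g]\,\nu_p[\phi(\Xi)]\to0\quad\text{as }p\uparrow p_c.\qedhere
\]
\end{proof}

\section{Convergence to the fixed point: proof of Theorem~\ref{th:main}}

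\noindent Fix a good sequence, and let $\Xi_\infty,\Xi^1,\Xi^2,\Xi^3$ be independent copies of the limiting profile. We will derive distributional equations for $\Xi_\infty$ and solve them. We then strengthen the topology, and finally move from $p<p_c$ to $p=p_c$.

\subsection{Splitting a cluster}
\noindent Let $j\in\{2,3\}$ and $\mathbf x=(x_1,\dots,x_j)$. A vertex is a \emph{centre} for $\mathbf x$ if it has edge-disjoint open paths to $x_1,\dots,x_j$. Suppose that $o$ is a centre and that, for each $i$, some bridge separates $o$ from $x_i$. Let $e_i$ be the first such bridge, oriented away from $o$. These edges are distinct. Deleting them splits $K$ into a part $S\ni o$ and parts $H_i\ni x_i$, for $1\le i\le j$. We call $(S,e_1,\dots,e_j)$ the \emph{core}.

\begin{prop}\label{prop:core}
We have
\[
\lim_{R\to\infty}\limsup_{p\uparrow p_c}\ \chi^{-j}\sum_{\mathbf x}\PP_p\big(o\text{ is a centre, but there is no core with }S\subset B_R\big)=0 .
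\]
\end{prop}

\begin{proof}
By the BK inequality, the terms with some $x_i\in B_R$ contribute at most $j|B_R|/\chi$. For the others, fix edge-disjoint open paths $\gamma_i$ from $o$ to $x_i$, and apply Proposition~\ref{prop:flow} with $W=B_r$, where $r<R$. The first alternative contributes at most $|B_r|^j\theta(B_r,R)$.

In the second alternative, each $\gamma_i$ leaves $W'$ exactly once and does not return. If the clusters of the $x_i$ off $W'$ are distinct, then the $j$ open edges leaving $W'$ are bridges, and there is a core with $S\subset W'\subset B_R$.

Otherwise, take a shortest open path off $W'$ joining two different paths $\gamma_i$ and $\gamma_{i'}$. (It may have length zero.) It uses no edge of $\gamma_1,\dots,\gamma_j$, and its endpoints $z\in\gamma_i$ and $z'\in\gamma_{i'}$ lie outside $B_r$. So the connections $o\lr z$, $z\lr z'$, $z'\lr o$, $z\lr x_i$ and $z'\lr x_{i'}$ occur disjointly, together with the remaining path if $j=3$. This case contributes at most
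\[
6\sum_{z\notin B_r}T(o,z)T^2(z,o).
\]
Let $R\to\infty$ and then $r\to\infty$, using \eqref{eq:tri}.
\end{proof}

We next show that the condition that the parts $H_i$ avoid one another has no effect on their limiting shapes.

\begin{prop}\label{prop:factor}
Let $S$ be a finite set and let $b_1,\dots,b_j\notin S$ be distinct. Let $H_i$ be the cluster of $b_i$ off $S$. There is a constant $q=q(S,b_1,\dots,b_j)$, not depending on the good sequence, such that
\[
\chi^{-j}\EE_p\Big[\I{H_1,\dots,H_j\text{ distinct}}\prod_i|H_i|\;\Psi\big((\Xi(H_i,b_i))_{i\le j}\big)\Big]\to q\,\EE\big[\Psi(\Xi^1,\dots,\Xi^j)\big]
\]
for all bounded continuous $\Psi$.
\end{prop}

\begin{proof}
We may assume that $\Psi$ is a Lipschitz function of finitely many coordinates. Take independent configurations $\omega_1,\dots,\omega_j$, where $\omega_i$ has the law $\nu_p$ with root $b_i$ in place of $o$. Let $K_i'$ be the cluster of $b_i$ in $\omega_i$, and let $y^i_1,y^i_2,\dots$ be uniform points of $K_i'$. Define $K_i\subset K_i'$ recursively as the cluster of $b_i$ in $\omega_i$ off $S\cup K_1\cup\dots\cup K_{i-1}$.

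Exploring the clusters $H_1,\dots,H_j$ one after another shows that the left-hand side in the statement equals
\begin{equation}\label{eq:seq}
\EE\big[\mathbbm{1}_{\mathcal A}\,\Psi\big((\Xi(K_i,b_i))_{i\le j}\big)\big],\qquad\mathcal A=\{y^i_1\in K_i\text{ for all }i\}.
\end{equation}
Here the profile of $K_i$ may be formed from those points $y^i_k$ which fall in $K_i$.

Choose $r$ so that $B_r$ contains $S$ and the $b_i$, and let $R>r$. Call $y\in K_i'$ \emph{spoilt} if $y\in B_R$, or if the backbone $\beta(b_i,y)$ in $\omega_i$ meets $K_{i'}'\setminus B_r$ for some $i'<i$. The BK inequality gives
\[
\PP(z\in K'_{i'})\le T^2(b_{i'},z),\qquad\PP\big(z\in\beta(b_i,y^i_1)\big)\le T(b_i,z).
\]
So the probability that $y^i_k$ is spoilt is at most
\begin{equation}\label{eq:spoilt}
|B_R|/\chi+\sum_{i'<i}\ \sum_{z\notin B_r}T^2(b_{i'},z)T(z,b_i).
\end{equation}
This is also a bound on the expected proportion of spoilt vertices in $K_i'$. By \eqref{eq:cut}, the event $\Cut(B_r,R)$ fails for $\omega_i$ with probability at most $|B_r|\theta(B_r,R)+|B_R|/\chi$. Both bounds tend to zero if we let $p\uparrow p_c$, then $R\to\infty$, and then $r\to\infty$.

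Suppose that $\Cut(B_r,R)$ holds for $\omega_i$, with set $W'$, and that $K_i\not\subset B_R$. Then $K_i$ contains the unique open edge leaving $W'$. If $y$ is not spoilt, the part of $\beta(b_i,y)$ beyond this edge avoids $S$ and all of the earlier clusters. Hence $y\in K_i$, and its distances from $b_i$ in $K_i$ and in $K_i'$ differ by at most $|B_R|$. If neither $y$ nor $y'$ is spoilt, then a geodesic between them in $K_i'$ stays beyond the same edge and lies in $\beta(b_i,y)\cup\beta(b_i,y')$. It therefore lies in $K_i$.

Let $\mathcal A_R=\{K_i\not\subset B_R\text{ for all }i\}$. The preceding paragraph shows that $\mathcal A$ and $\mathcal A_R$ agree unless one of the events $\Cut(B_r,R)$ fails or some $y_1^i$ is spoilt. Together with the tightness of $|K_i'|/\chi^2$, it also shows that \eqref{eq:seq} differs from
\begin{equation}\label{eq:seq2}
\EE\big[\mathbbm{1}_{\mathcal A_R}\Psi\big((\Xi(K'_i,b_i))_{i\le j}\big)\big]
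\end{equation}
by an amount which vanishes in the same iterated limit.

The indicator of $\mathcal A_R$ is continuous at every point of $\Omega_1^j$. Indeed, if a finite set is left by just one open edge, then a simple open path between two of its vertices cannot leave it. By induction on $i$, the intersection of $K_i$ with any finite set is therefore locally constant as a function of $(\omega_1,\dots,\omega_j)$ at such a point.

Proposition~\ref{prop:indep} now shows that \eqref{eq:seq2} converges to $q_R\,\EE[\Psi(\Xi^1,\dots,\Xi^j)]$. Here $q_R$ is the probability of $\mathcal A_R$ when the $\omega_i$ are independent, with law $\nu$ rooted at $b_i$. The numbers $q_R$ decrease to a limit $q$, and the result follows.
\end{proof}

\subsection{The distributional equations}
\noindent Let $\fix_j$ be the profile obtained by gluing $\Xi^1,\dots,\Xi^j$ at their roots, as follows. Write $\Xi^i=(m^i,(D^i_{kl}))$.
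\begin{itemize}
\item The mass of $\fix_j$ is $m=m^1+\dots+m^j$.
\item Distances within a copy are unchanged. Point $k$ of copy $i$ is at distance $D^i_{0k}+D^{i'}_{0l}$ from point $l$ of a different copy $i'$.
\item The first $j$ points of $\fix_j$ are the points numbered $1$ in the $j$ copies.
\item Each later point independently chooses copy $i$ with probability $m^i/m$, and is the first unused point of that copy with number at least $2$.
\end{itemize}

\begin{prop}\label{prop:eqs}
There exist $a,\alpha,\kappa\in(0,\infty)$ such that $\chi(p)\sim a/(p_c-p)$ and such that, along every good sequence and for all bounded continuous $\phi$,
\begin{equation}\label{eq:eqs}
\nu_p[D_{01}\,\phi(\Xi)]\to\kappa\,\EE[\phi(\fix_2)],\qquad\nu_p[m\,\phi(\Xi)]\to\alpha\,\EE[\phi(\fix_3)].
\end{equation}
\end{prop}

\begin{proof}
We may again take $\phi$ to be a Lipschitz function of finitely many coordinates. For $\mathbf x$ in a single cluster, let $\Phi(\mathbf x)$ be the expectation of $\phi$ at the profile of that cluster whose first $j$ points are $x_1,\dots,x_j$, the later ones being uniform. Set $\Phi(\mathbf x)=0$ otherwise. We use three weights $\psi(w,\mathbf x)\in[0,1]$, each of which vanishes unless $w$ is a centre for $\mathbf x$.
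\begin{enumerate}
\item For $j=2$, let $\psi$ be the indicator that $w$ is the tail of a bridge separating $x_1$ from $x_2$, oriented towards $x_2$. Then $\sum_w\psi$ is the number $L(x_1,x_2)$ of such bridges.
\item For $j=2$, let $\psi$ be the proportion of geodesics from $x_1$ to $x_2$ which visit $w$. Then $\sum_w\psi=d(x_1,x_2)+1$.
\item For $j=3$, let $\psi$ be the reciprocal of the number of centres, if $w$ is one. A centre always exists, so $\sum_w\psi=1$.
\end{enumerate}
In each case, the mass-transport principle gives
\begin{equation}\label{eq:mtp}
\chi^{-j}\sum_{\mathbf x:\,x_1=o}\EE_p\Big[\Phi(\mathbf x)\sum_w\psi(w,\mathbf x)\Big]=\chi^{-j}\sum_{\mathbf x}\EE_p\big[\psi(o,\mathbf x)\Phi(\mathbf x)\big].
\end{equation}

When there is a core $\mathfrak s=(S,e_1,\dots,e_j)$, the weight $\psi(o,\mathbf x)$ is a function $\psi(\mathfrak s)$ of the core alone. A given possible core occurs precisely when two independent events occur. The first is that the edges of $S$ and the $e_i$ are open, and all other edges touching $S$ are closed. Call its probability $\pi_p(\mathfrak s)$. The second is that the clusters $H_i$ of $e_i^+$ off $S$ are distinct, and $x_i\in H_i$ for each $i$.

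For fixed $\mathfrak s$, the part $S$ changes rescaled masses and distances by $O(1/\chi)$. It receives a given sample point with probability $|S|/|K|$, which is negligible. Thus, by Proposition~\ref{prop:factor}, the contribution of $\mathfrak s$ to the right-hand side of \eqref{eq:mtp} converges to
\[
\psi(\mathfrak s)\,\pi_{p_c}(\mathfrak s)\,q(S,e_1^+,\dots,e_j^+)\,\EE[\phi(\fix_j)].
\]
There are finitely many cores with $S\subset B_R$. So Proposition~\ref{prop:core} allows us to sum over $\mathfrak s$, and \eqref{eq:mtp} converges to $c_\psi\EE[\phi(\fix_j)]$. The constant $c_\psi$ is at most 1, by the BK inequality. It does not depend on the good sequence, so for $\phi=1$ the convergence holds as $p\uparrow p_c$ without restriction.

In case (1), with $\phi=1$, Russo's formula shows that the left-hand side of \eqref{eq:mtp} is $p\chi'/\chi^2$. So $-(1/\chi)'\to c_\psi/p_c$. Integrating up to $p_c$ gives $1/\chi=(c_\psi/p_c+o(1))(p_c-p)$. By \eqref{eq:known}, $c_\psi>0$, and we take $a=p_c/c_\psi$.

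In cases (2) and (3), the left-hand side of \eqref{eq:mtp} is $\nu_p[(D_{01}+1/\chi)\phi(\Xi)]$ and $\nu_p[m\phi(\Xi)]$ respectively. This proves \eqref{eq:eqs}. We have $\kappa>0$ because $d\ge L$, and $\alpha>0$ because $m$ is tight in $(0,\infty)$.
\end{proof}

\subsection{The reduced trees}
\noindent The second equation in \eqref{eq:eqs} is the fixed point equation of \cite{AG}, for a space of random total mass. As in that paper, we first find the two-point distance and then show that it determines everything else.

Let $Z$ be a standard normal random variable, independent of a BCRT with uniform points $y_0,y_1,\dots$. Define
\[
\Xi_*=\Big(\alpha Z^2,\ \big(\kappa|Z|\,\dd(y_k,y_l)\big)_{k,l\ge0}\Big).
\]

\begin{prop}\label{prop:ident}
The profile $\Xi_\infty$ has the same distribution as $\Xi_*$.
\end{prop}

\begin{proof}
Let $u(s,h)=\EE[e^{-sD_{01}-hm}]$, evaluated for $\Xi_\infty$. This function is continuous on $[0,\infty)^2$. Taking exponential test functions in \eqref{eq:eqs} gives
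\[
-\partial_hu(0,h)=\alpha\,u(0,h)^3\quad(h>0),\qquad-\partial_su(s,h)=\kappa\,u(s,h)^2\quad(s>0).
\]
Since $u(0,0)=1$, it follows that
\[
u(s,h)=\frac1{\kappa s+\sqrt{1+2\alpha h}} .
\]
We obtain the same function for $\Xi_*$, because the Rayleigh density gives
\[
\EE\big[e^{-h\alpha Z^2};\,|Z|\dd(y_0,y_1)\in dt\big]
=\sqrt{\frac2\pi}\int_0^\infty\frac t{z^2}\,e^{-\frac{(1+2\alpha h)z^2}{2}-\frac{t^2}{2z^2}}\,dz\,dt
=e^{-t\sqrt{1+2\alpha h}}\,dt .
\]

Let $\Xi^{[N]}$ denote the mass together with the distances between the first $N$ points. We have shown that $\Xi_\infty^{[2]}$ and $\Xi_*^{[2]}$ have the same law. By \eqref{eq:eqs}, the law of $\Xi_\infty$ biased by $m/\alpha$ is that of $\fix_3$.

The profile $\Xi_*$ has this property too. Indeed, $\alpha Z^2$ has the Gamma distribution with shape $1/2$ and mean $\alpha$. The sum of three independent copies is Gamma with shape $3/2$, which is the size-biased law. The proportions which the three copies contribute form a $\mathrm{Dirichlet}(1/2,1/2,1/2)$ vector, independent of the sum. Since distances in $\Xi_*$ scale as the square root of the mass, the claim follows from Theorem~\ref{th:aldous}.

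For $N\ge3$, the first $N$ points of $\fix_3$ involve at most $2+(N-3)=N-1$ points from any one copy, including its root. As $m>0$, the law of $\Xi^{[N]}$ is therefore determined by that of $\Xi^{[N-1]}$, in the same way for both profiles. We conclude by induction on $N$.
\end{proof}

\subsection{The Gromov--Hausdorff--Prokhorov topology}
\noindent We use an argument of Kozma and Nachmias \cite{KN}, which we recall. Write $\mathcal B(v,r)$ for the ball of radius $r$ about $v$ in its cluster, and say that $v$ \emph{reaches} $r$ if some vertex of the cluster is at distance exactly $r$ from $v$. Let $\Gamma(r)$ be the supremum of the probability that $v$ reaches $r$, over all $p\le p_c$, all subgraphs of $G$ and all of their vertices $v$. For percolation on any subgraph, with $p\le p_c$,
\begin{equation}\label{eq:thin}
\PP\big(v\text{ reaches }3r,\ |\mathcal B(v,2r)|\le\epsilon r^2\big)\le\epsilon r\,\Gamma(r)^2 .
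\end{equation}
To see this, explore the cluster level by level, and stop at the first level in $(r,2r]$ with at most $\epsilon r$ vertices. On the event in \eqref{eq:thin}, such a level exists and is non-empty, so $v$ has reached $r$. One of its vertices must then reach $r$ in the unexplored subgraph.

By \eqref{eq:known} and \eqref{eq:thin}, we have $\Gamma(3r)\le C/(\sqrt\epsilon\,r)+\epsilon r\Gamma(r)^2$. Take $\epsilon=A^{-4/3}$, for a large constant $A$. Then $\Gamma(r)\le A/r$ implies that $\Gamma(3r)\le(C+1)A^{2/3}/r\le A/(3r)$. By induction and monotonicity, $\Gamma(r)\le 3A/r$ for all $r$. So the right-hand side of \eqref{eq:thin} is at most $C\epsilon/r$.

\begin{prop}\label{prop:sub}
Under $\nu_p$, as $p\uparrow p_c$,
\[
\big(\omega,\ |K|/\chi^2,\ \widehat K\big)\convdist\big(\omega_\infty,\ \alpha Z^2,\ (\TT,\dd,\mm)\big),
\]
with the GHP topology in the last coordinate. The three limits are independent.
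\end{prop}

\begin{proof}
Distances in $\widehat K$ are given by $D_{kl}/(\sigma\sqrt m)$. So Propositions~\ref{prop:indep} and \ref{prop:ident} give the stated joint convergence at the level of distance matrices. It remains to check the second hypothesis of Theorem~\ref{th:ghp}. We may then apply that theorem conditionally on any cylinder event for $\omega$ and any interval for $m$ having positive limiting probability.

Fix $\delta>0$ and let $r=\lceil\delta\chi\rceil$. Call $z\in K$ \emph{thin} if $|\mathcal B(z,7r)|\le\epsilon r^2$. Suppose first that $z$ is thin and $d(o,z)\ge4r$. Fix a residue $t$ modulo $r$. A geodesic from $o$ to $z$ contains a vertex $w$ such that $J=d(o,w)\equiv t$ and $3r\le d(w,z)<4r$. Delete the edges touching $\mathcal B(o,J-1)$. In what remains, $w$ reaches $3r$, and its ball of radius $2r$ lies in $\mathcal B(z,7r)$.

We may apply \eqref{eq:thin} conditionally on the exploration up to level $J$. The $\PP_p$-probability that such a vertex $z$ exists is therefore at most
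\[
\frac{C\epsilon}r\sum_{J\equiv t}\EE_p\big|\{w\in K:d(o,w)=J\}\big| .
\]
Averaging over $t$ gives the bound $C\epsilon\chi/r^2$.

Suppose next that $z$ is thin and $d(o,z)<4r$. Then $|\mathcal B(o,3r)|\le\epsilon r^2$. So either $|K|\le\epsilon r^2$, or the event in \eqref{eq:thin} occurs at $o$.

On $\{m\le M\}$, the density of $\nu_p$ with respect to $\PP_p$ is at most $M\chi$. Hence
\[
\nu_p(\text{some vertex is thin})\le\nu_p(m>M)+\nu_p\big(m\le\epsilon r^2/\chi^2\big)+CM\epsilon(\delta^{-2}+\delta^{-1}).
\]
Since $m$ is tight in $(0,\infty)$, the right-hand side is uniformly small if $M$ is large and $\epsilon$ is then chosen small. This gives the required lower bound on the measures of balls.
\end{proof}

\subsection{Passing to the critical point}
\noindent Let $g$ be a function of finitely many edges and let $F$ be a GHP-continuous function, both bounded by $1$. For $M>1$, set
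\[
Y_n=g(\omega)F(\widehat K)\I{n\le|K|\le Mn}.
\]
For $\lambda>0$ and large $n$, define $p(n,\lambda)$ by $\chi(p(n,\lambda))=\sqrt n/\lambda$. The density of $\alpha Z^2$ is $(2\pi\alpha t)^{-1/2}e^{-t/(2\alpha)}$. Removing the size-bias in Proposition~\ref{prop:sub} and changing variables, we obtain
\begin{equation}\label{eq:lambda}
\sqrt n\,\EE_{p(n,\lambda)}[Y_n]\to\nu[g]\,\EE[F(\TT)]\int_1^M\frac{e^{-\lambda^2t/(2\alpha)}}{\sqrt{2\pi\alpha}\;t^{3/2}}\,dt .
\end{equation}

We compare this with $p_c$ by a standard exploration argument (see, for example, \cite{DM,Hder}). Reveal the edges on which $g$ depends. Then explore $K$ one edge at a time, stopping when it is exhausted or more than $Mn$ vertices have been found. This determines $Y_n$. Let $N$ be the number of revealed edges, and let $X$ be the sum of $\omega(e)-p$ over these edges. Then
\[
\frac{d}{dp}\EE_p[Y_n]=\frac{\EE_p[Y_nX]}{p(1-p)},\qquad\EE_p[X^2]=p(1-p)\EE_p[N].
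\]
For $p\le p_c$, the bounds \eqref{eq:known} give $\EE_p[N]\le C\sqrt{Mn}$ and $\EE_p[Y_n^2]\le C/\sqrt n$. By the Cauchy--Schwarz inequality, the derivative is at most $CM^{1/4}$ in absolute value on $[p_c/2,p_c]$. Since $p_c-p(n,\lambda)\le C\lambda/\sqrt n$, we have
\[
\sqrt n\,\big|\EE_{p_c}[Y_n]-\EE_{p(n,\lambda)}[Y_n]\big|\le CM^{1/4}\lambda .
\]
Letting $\lambda\downarrow0$ in \eqref{eq:lambda} now yields
\[
\sqrt n\,\EE_{p_c}[Y_n]\to\sqrt{\frac2{\pi\alpha}}\;\nu[g]\;\EE[F(\TT)]\;\big(1-M^{-1/2}\big).
\]
Finally, $\sqrt n\,\PP_{p_c}(|K|>Mn)\le CM^{-1/2}$. Taking $g=F=1$ and letting $M\to\infty$ gives the asymptotics of the volume tail. The general case then gives the joint convergence, since $\PP(U^{-2}\le M)=1-M^{-1/2}$. Together with Proposition~\ref{prop:eqs}, this proves Theorem~\ref{th:main}. \hfill$\Box$

\begin{proof}[Proof of Corollary~\ref{cor:arm}]
By \eqref{eq:thin}, the probability that $o$ reaches $r$ while $|K|<\eta r^2$ is at most $C\eta/r$. By the mass-transport principle, $o$ is a uniform vertex of $K$, conditionally on the isomorphism class of $K$. Let $H$ be the greatest distance from a uniform point of the BCRT, independent of $U$. Theorem~\ref{th:main} gives
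\[
r\,\PP_{p_c}\big(o\text{ reaches }r,\ |K|\ge\eta r^2\big)\to\sqrt{\frac2{\pi\alpha\eta}}\;\PP\big(U\le\sigma\sqrt\eta\,H\big).
\]
As $\eta\downarrow0$, the right-hand side tends to $\sqrt{2/(\pi\alpha)}\,\sigma\,\EE[H]=2\kappa/\alpha$.
\end{proof}

\section{Concluding remarks}

\subsection{Related work}
\noindent The incipient infinite cluster was first constructed by Kesten \cite{Kes}, in two dimensions. On high-dimensional $\mathbb Z^d$, van der Hofstad and J\'arai \cite{HJ} constructed it by the lace expansion, in particular as the limit of the measures $\nu_p$. Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} gave a construction which starts from pointwise estimates on the two-point function.

Hara and Slade \cite{HS00} obtained sharp asymptotics for the cluster size on high-dimensional lattices. The closest work to Theorem~\ref{th:main} is that of Blanc-Renaudie and Hutchcroft \cite{BRH} on the scaling limit of high-dimensional clusters in $\mathbb Z^d$, which also concerns their embedding in space. Related limit theorems are known for the hypercube \cite{BBN} and for long-range percolation \cite{Hlr}. We claim no novelty for lattices in the regime of the lace expansion. Our contribution is to replace all such model-specific input by \eqref{eq:tri}.

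Several of our tools are classical. The diagrammatic bounds, and the device of building one cluster off another, go back to \cite{AN}. The comparison of forward and backward ergodic averages is due to Hopf \cite{Hopf}. The measure $\mu_{\Lambda,\Lambda'}$ is modelled on Sullivan's construction of an invariant measure for the geodesic flow from a conformal density \cite{Sul}.

Proposition~\ref{prop:ident} is a variant of the uniqueness theorem of \cite{AG}. That theorem does not apply directly, because we do not know in advance that a subsequential limit is scale-invariant. The first equation in \eqref{eq:eqs} takes the place of the smoothing transform used there.

\subsection{Convergence}
\noindent Our proof combines compactness with uniqueness, and so it gives no rate of convergence. Nor does it treat conditioning on the exact event $\{|K|=n\}$, which would require a local limit theorem for the volume. Finally, Proposition~\ref{prop:stat} relies on unimodularity. The triangle condition holds on every non-unimodular transitive graph \cite{Hnon}, and it is natural to ask whether Theorem~\ref{th:main} extends to these graphs.

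\end{document}
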